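# A rigid fat point

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a finite-dimensional local commutative $\mathbb Q$-algebra $A\ne\mathbb Q$, with residue field $\mathbb Q$, such that $T^1(A)=0$. This answers the long-standing question of whether rigid zero-dimensional singularities exist. The maximal ideal satisfies $\mathfrak m^4=0$, and this exponent is optimal.

## 1. Introduction

Manetti [M] showed that extended deformation functors are controlled by their tangent spaces. Pridham [P] and Lurie [L] completed the identification of such functors with dg Lie algebras. This theory does not say which functors arise from actual objects. For Artinian algebras even the first question has been open: can the classical deformation functor of a singular one be trivial?

For $A=\operatorname{Sym}V/I$, the tangent space of that functor is
$$T^1(A)=\operatorname{coker}\big(\operatorname{Der}(\operatorname{Sym}V,A)\to \operatorname{Hom}(I,A)\big),$$
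and $A$ is *rigid* if $T^1(A)=0$. Rigid singularities of higher dimension are classical. See [G], [H] and [J3] for background on rigidity and on the zero-dimensional case.

The best previous results control the negative part of $T^1$. Iarrobino–Emsalem [IE] and Shafarevich [S] found fat points that deform only to fat points of the same type, but these have moduli. Jelisiejew [J1, J2] developed the condition $T^1_{<0}=0$ into a general method, and Satriano–Staal [SS] found very small elementary components of Hilbert schemes. To my knowledge, no nonreduced finite commutative algebra was known to be rigid, even in the weaker sense of having an open isomorphism class.

**Theorem.** *There is a standard graded algebra $A=\mathbb Q\oplus A_1\oplus A_2\oplus A_3$ of finite dimension, with $A_3\neq0$, such that $T^1(A)=0$.*

The vanishing of $T^1$ is a rank condition on the structure constants. Hence rigid fat points exist over every field of characteristic zero or of sufficiently large characteristic. It also follows that a Hilbert scheme of points can have a component whose general members are all isomorphic to one nonreduced scheme.

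The exponent cannot be lowered. Suppose $\mathfrak m\neq 0=\mathfrak m^3$ over $\overline{\mathbb Q}$, with Hilbert function $(1,n,r)$, and put $s=\binom{n+1}2$.

- If $n\le2$ or $r\le2$, the algebra is smoothable ([F], [CEVV, Prop. 4.10]).
- If $3\le r\le s-3$, then $r(s-r)\ge n^2$, so $T^1_0\ne0$.
- In the remaining cases there are at least four cubic minimal relations. They can be sent arbitrarily to $A_2$, so $T^1_{-1}\neq0$.

**Method.** The algebra is defined by a cubic map $\operatorname{Sym}^3V\to W$, so that $A_2\subset\operatorname{Hom}(V,W)$. We make $A_2$ occupy between one half and two thirds of this space. In that range, general position kills $T^1_1$ and reduces $T^1_0$ to a formal calculation. We then fix the general parameters themselves by encoding their rational coordinates in a configuration of points and lines. This use of incidence constructions goes back to von Staudt and Mnëv, and to Vakil [V] in deformation theory. The example is very large, and we do not estimate its length.

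## 2. Notation

We work over $k=\overline{\mathbb Q}$ and make all general choices rational. Put $K=k(t)$. Let $P_n$ be the space of polynomials in $t$ of degree at most $n$. Fix
$$d=100,\qquad D=6d,\qquad g=5000,\qquad u=gN,$$
with $N$ sufficiently large. The symbol $O(1)$ means bounded independently of $N$.

Let $\dim L=\dim U=u$, $M=L\oplus U$ and $\dim W=3.9u$. A triple wedge product always means its component in the summand $T_0=L\otimes\Lambda^2U$ of $\Lambda^3M$. Wedge products are $k[t]$-linear. Put
$$T=T_0\otimes P_D,\qquad \mathbb H=\operatorname{Hom}(T,W).$$

A *slot* $V_i=M_i\otimes P_{d_i}$ is one of the following three spaces, with associated data $R_i$ and $\rho_i$.

| slot | $M_i$ | $d_i$ | $R_i\subset\Lambda^2M$ | $\rho_i$ |
|---|---|---|---|---|
| $X$ | $L$ | $d$ | $\Lambda^2U$ | 1 |
| $Y$ | $U$ | $3d$ | $L\otimes U$ | 2 |
| $Z$ | $U$ | $2d$ | $L\otimes U$ | 1 |

The wedge product $X\otimes Y\otimes Z\to T$ is onto, so we regard elements of $\mathbb H$ as trilinear maps. For $C\subset\mathbb H$, let $E_i(C)\subset\operatorname{Hom}(V_i,W)$ be spanned by the maps
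$$\xi\mapsto w(\xi\wedge r),\qquad w\in C,\quad r\in R_i\otimes P_{D-d_i}.$$

Call $e=(l+tl')\wedge y$ *special* if $l,l'\in L$ are independent and $0\ne y\in U$. For $e$ special or zero, put $T_e=e\wedge(U\otimes P_{D-1})$, and let $\mathbb H_e\subset \mathbb H$ consist of the maps that vanish on $T_e$.

In §§2–4 we consider a tuple of at most twelve elements $w_\nu\in\mathbb H_{e_\nu}$. We attach to it the following objects.

- $H$ is the space with basis the $w_\nu$, and $\iota:T\otimes H\to W$ is evaluation. It factors through $\Omega=\bigoplus (T/T_{e_\nu})\otimes w_\nu$.
- $J=\bigoplus Ke_\nu\otimes w_\nu$. If a polynomial element $r\in J$ has degree at most $n$, then $\iota(\xi\wedge r)=0$ whenever $\deg\xi\le D-n$.
- $\Xi\subset L\cup U$ is a basis of the span of the vectors $l,l',y$ occurring in the $e_\nu$. Thus $|\Xi|\le36$.

Fix three slots and put $D'=d_1+d_2+d_3$. A map with values in $R_i\otimes Q$ or $T_0\otimes Q$ is said to have *coefficients in* $Q$.

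A bilinear map $M_2\times M_3\to R_1\otimes Q$ is *split* if it has the form $x\wedge\theta(y)+\theta'(x)\wedge y$ with $\theta,\theta'$ linear. Let $\mathcal S_1$ be the space of trilinear maps $\theta(x_1)\wedge x_2\wedge x_3$ on $M_1\times M_2\times M_3$, and define $\mathcal S_2,\mathcal S_3$ similarly. A trilinear map is *split* if it lies in $(\mathcal S_1+\mathcal S_2+\mathcal S_3)\otimes Q$.

Put $\mu=x_1\wedge x_2\wedge x_3$. It is zero unless exactly one slot is $X$. Reducing modulo each $x_i$ shows that
$$f_1+f_2+f_3=0,\ f_i\in\mathcal S_i\quad\Longrightarrow\quad f_i\in k\mu.\tag{1}$$

**Lemma 1.** *Let $0\to\mathcal E''\to\mathcal E'\to\mathcal E$ be a complex of trivial bundles on an affine space, exact on fibres outside a closed set of codimension at least three. A polynomial section of $\mathcal E$ that lies generically in the image has a polynomial lift.*

*Proof.* On the open set, the obstruction lies in $H^1(\mathcal E'')=0$. The lift extends by Hartogs' theorem. ∎

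Here is a consequence. Let $J'\subset\Lambda^2\langle\Xi\rangle\otimes Q$ be a subspace, and let $\varphi$ be bilinear with
$$\varphi(x,y)\in(x\wedge M+y\wedge M)\otimes Q+J'\quad\text{for general }x,y.\tag{2}$$
Then $\varphi$ is a split map plus a $J'$-valued map. Indeed, when $x,y$ are independent modulo $\Xi$, the two summands in (2) meet trivially, and the kernel of $(\theta,\theta')\mapsto x\wedge\theta+\theta'\wedge y$ has basis $(x,0),(0,y),(y,-x)$. Apply Lemma 1 and take bihomogeneous parts.

## 3. General position

A *system* consists of finite sets $I_1,I_2,I_3$, integers $n_i$, and a finite set $\Sigma\subset\bigoplus_iP_{D-n_i}^{I_i}$. We use the following three, with the slots in any order.

- **I.** $|I_1|=1$, $I_2=I_3=\emptyset$, $n_1=D-d_1+1$, and $\Sigma=\{t^a:0\le a<d_1\}$.
- **II.** For $D'\le D$: $|I_i|=1$, $n_i=D-D'$, and $\Sigma=\{t^a(1,1,1):0\le a\le D'\}$.
- **III.** $n_i=D-d_i$. The standard basis vectors are $\epsilon_1(b,c),\epsilon_2(a,c),\epsilon_3(a,b)$, for $0\le a<d_1$, $0\le b<d_2$, $0\le c<d_3$. The set $\Sigma$ consists of all $\sigma(a,b,c)$ and $t\sigma(a,b,c)$, where
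$$\sigma(a,b,c)=t^a\epsilon_1(b,c)+t^b\epsilon_2(a,c)+t^c\epsilon_3(a,b).$$

**Lemma 2.** *For each system and any $K$-linear surjections $K^{I_i}\to K^{r_i}$, the image of $\Sigma$ spans a $k$-space of dimension at least $\frac23\sum d_ir_i$.*

In particular, the $i$-th components of $\Sigma$ span $K^{I_i}$.

*Proof.* This is clear for I and II. For III, let $\omega$ be the dimension, and project to the first two summands. Let $r_1'$ be the $K$-rank of the images of the vectors $\epsilon_1(b+1,c)-t\epsilon_1(b,c)$. Let $r_2'$ be the corresponding rank for $\epsilon_2(a+1,c)-t\epsilon_2(a,c)$.

The projection to the first summand contains $d_1r_1'$ independent multiples of the first differences. Modulo their $K$-span, it contains $t^n\epsilon_1(0,c)$ for all $n<d_1+d_2$. The elements $\sigma(a+1,b,c)-t\sigma(a,b,c)$ have zero first component and span at least $d_2r_2'$ dimensions. Hence
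$$\omega\ge(d_1+d_2)r_1+d_2(r_2'-r_1').$$
By symmetry, $\omega\ge(d_1+d_2)r_2+d_1(r_1'-r_2')$. Combining these with weights $d_1,d_2$ gives $\omega\ge d_1r_1+d_2r_2$. Now average over the three pairs of slots. ∎

**Proposition 3.** *Fix the $e_\nu$. For general $(w_\nu)$, the following holds for all slots, all three systems, and all subspaces $N_i\subset P_{n_i}\otimes H$ with $\dim N_i\le\rho_i(D-d_i+2)$.*

*(a) For $j\in I_i$, let $\varphi_j$ be a bilinear map of the two variables other than $x_i$, with values in $R_i\otimes N_i$. For $\sigma\in\Sigma$, let $\beta_\sigma$ be a split trilinear map with coefficients in $P_D\otimes H$. Put*
$$o_\sigma=\beta_\sigma+\sum_i\sum_{j\in I_i}\sigma_j\,x_i\wedge\varphi_j .$$
*If $\iota o_\sigma=0$ for all $\sigma$, then each $\varphi_j$ is a split map plus a $J$-valued map, both with coefficients in $N_i$.*

*(b) The map $\iota$ is injective on split trilinear maps with coefficients in $P_D\otimes H$.*

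*(c) With $N_1$ as in system I, if $r\in R_1\otimes N_1$ and $\iota(t^ax\wedge r)=0$ for all $x\in M_1$ and $0\le a<d_1$, then $r\in J$.*

*Proof.* We prove the following claim: *if all $\iota o_\sigma$ vanish, then all $o_\sigma$ vanish in $\Omega$.*

**Step 1: the claim suffices.** Call a basis of $M$ *adapted* if it contains $\Xi$ and lies in $L\cup U$. A *test triple* consists of distinct basis vectors $x_i\in M_i$ outside $\Xi$. A function of pairs of distinct basis vectors outside $\Xi$ is *tame* if every monomial in its value at $(x,y)$ contains $x$, contains $y$, or lies in $\Lambda^2\langle\Xi\rangle$. Split maps are tame.

Let $\pi$ be a monomial of $R_1$ that is not allowed by this condition at $(x_2,x_3)$. Complete these vectors to a test triple with $x_1$ not in $\pi$. Then
$$[x_1\wedge\pi]\,o_\sigma(x_1,x_2,x_3)=\sum_{j\in I_1}\sigma_j\,[\pi]\varphi_j(x_2,x_3),\tag{3}$$
where brackets denote coefficients. The left side is well defined on $\Omega$, since all monomials occurring in $T_{e_\nu}$ have at least two factors in $\Xi$. If it vanishes for all $\sigma$, Lemma 2 gives $[\pi]\varphi_j(x_2,x_3)=0$.

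Thus vanishing in $\Omega$ makes the $\varphi_j$ tame in every adapted basis. The coefficients of $x_1\wedge\Lambda^2\langle\Xi\rangle$ show likewise that their $\Lambda^2\langle\Xi\rangle$-components lie in $J$. So (2) holds, which gives (a). Taking $\varphi$ to be $r$ times a bilinear form gives (c). Taking $\varphi=0$ gives (b), because each monomial of a split map at a test triple has two factors outside $\Xi$.

**Step 2: reduction to one example.** The test triples of finitely many adapted bases span $M_1\otimes M_2\otimes M_3$. So we fix one basis and prove the claim on its test triples.

We enlarge the class of data. Allow $\beta_\sigma=\sum x_i\wedge\beta_{\sigma i}$ with arbitrary tame $\beta_{\sigma i}$. Also allow a tame function with coefficients in $P_{n_i}\otimes H$ to be added to $\varphi_j$. As the $N_i$ range over Grassmannians, these data form a closed cone.

By Step 1, the kernel of the linear map from data to the $\Omega$-valued functions $(o_\sigma)$ consists of tame data. The cone is stable under translation by this kernel, so its image is a closed cone too. The claim says that $\iota$ kills no nonzero element of this image. This is an open condition on $\iota\in\operatorname{Hom}(\Omega,W)$, so one example suffices.

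Partition the bases of $L$ and $U$ into *cells* of size $g$, each family indexed by $\mathbb Z/N$. Every monomial $\pi$ of $\Lambda^2U$ or $L\otimes U$ is *completed* by exactly one cell: the cell whose vectors $x$ make $x\wedge\pi$ have type $T_0$ and index sum zero. A cell of $U$ completes $ug$ monomials. A cell of $L$ completes between $ug/2-O(1)$ and $ug/2$.

Let $\Delta$ be the set of monomials of $T_0$ with index sum zero and at most one factor in $\Xi$. Write $W=W'\oplus W''$, with dimensions $3.8u$ and $0.1u$. Take $\iota=(\iota',\iota'')$, where $\iota''$ is general, and $\iota'$ is general among maps that vanish on the monomials outside $\Delta$.

**Step 3: $\iota'$ forces tameness.** Fix cells $B_i\subset M_i$, not necessarily distinct, and put $\mathfrak B=B_1\cup B_2\cup B_3\cup\Xi$. For each of these cells $B$, let $\Pi_B$ be the set of monomials completed by $B$ and disjoint from $\mathfrak B$.

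Only $O(1)$ monomials of $\Delta$ have two or more factors in $\mathfrak B$. Fix $\iota'$ injectively on their span tensored with $P_D\otimes H$, and call the image $W_0$. At a test triple in $B_1\times B_2\times B_3$, every other $\Delta$-monomial of $o_\sigma$ is $x_i\wedge\pi$ with $\pi\in\Pi_{B_i}$. Call the sum of these terms the *outer part*. The map $\iota'$ is still unconstrained on such monomials, and it must send all outer parts into $W_0$.

For each $B$, list the $\Pi_B$-components of the values $\varphi_j(x,y)$ that occur, where $j\in I_i$ and $B_i=B$. Give such a vector weight $d_i$. There are $O(1)$ of them, and the tame additions contribute nothing. Choose a $K$-basis from each list greedily, in order of increasing weight. Let $\omega$ be the total weight of these bases.

*Parameters.* A basis vector of weight $d_i$ has at most $|\Pi_B|\dim N_i\le2.51\,ugd_i$ coordinates. The other vectors are combinations of the basis whose coefficients are rational functions of bounded degree. The $N_i$ depend on $O(1)$ parameters. So the lists with a given pattern of basis vectors depend on at most
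$$2.51\,ug\,\omega+O(1)\tag{4}$$
parameters.

*Conditions.* Process the test triples one at a time. For each basis vector $x$, record the $K$-span of the listed vectors that have so far been multiplied by $x$. Apply Lemma 2 to each new triple, modulo the recorded spans. If the three recorded dimensions increase by $r_1,r_2,r_3$, the $k$-span of the outer parts grows by at least $\frac23\sum d_ir_i$.

The final dimension is therefore at least $\frac23\sum_x\omega_x$, where $\omega_x$ is the least weight of a basis of the sublist multiplied by $x$. The greedy basis of a sublist has least weight, and it contains every member of the full greedy basis that lies in that sublist. Each listed vector is multiplied by at least $g-38$ vectors $x$. Hence $\iota'$ must satisfy at least
$$(3.8u-O(1))\cdot\tfrac23(g-38)\,\omega\tag{5}$$
independent linear conditions.

We have $3.8\cdot\frac23\cdot4962>12570$, while $2.51\cdot5000=12550$. So (5) exceeds (4) when $\omega>0$ and $N$ is large. For general $\iota'$, therefore, $\omega=0$. The outer parts vanish, and the remaining $\Delta$-terms vanish by injectivity. This holds for all choices of cells. Applying (3) with $x_1$ in the cell completing $\pi$ shows that all $\varphi_j$ are tame.

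**Step 4: $\iota''$ handles tame data.** Put $Q=P_D\otimes H$ and $m=61\dim Q$. Given a test triple, choose disjoint sets $B_i\ni x_i$, each consisting of $m$ basis vectors of $M_i$ outside $\Xi$. Define $\mathfrak B$ as before, and fix $\sigma$.

On $B_1\times B_2\times B_3$, a monomial of $o_\sigma$ either has all its factors in $\mathfrak B$, or is an *outer* monomial $x_i\wedge x_j\wedge v$ with $v\notin\mathfrak B$. The outer terms containing $x_1\wedge x_2$ have the form
$$x_1\wedge x_2\wedge\big(v(x_1,x_3)+v'(x_2,x_3)\big).$$
Let $r_3$ be the dimension spanned by all the vectors in parentheses, and define $r_1,r_2$ similarly. We may assume that $r_3$ is the largest. The outer terms then depend on at most $3r_3u\dim Q+O(1)$ parameters.

For each $(x_1,x_2)$, take the span of these vectors as $x_3$ varies. In this $m\times m$ array of spaces, any row and any column together span all $r_3$ dimensions. So the dimensions in the array sum to at least $mr_3/2$. As in Step 3, we get at least $(0.1u-O(1))mr_3/2$ conditions on $\iota''$.

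This forces $r_3=0$. The remaining terms lie in a fixed subspace of $\Omega$ of dimension $O(1)$, on which $\iota''$ is injective. The claim follows. ∎

**Proposition 4.** *For general $(w_\nu)$, any two slots, and any $C_i\subset H$ of dimension $\rho_i$,*
$$E_1(C_1)\otimes V_2^*+V_1^*\otimes E_2(C_2)=\operatorname{Hom}(V_1\otimes V_2,W).$$

*Proof.* The condition is open because Grassmannians are complete. Take $\iota:\Omega\to W$ general among maps supported on $\Delta$. Then $E_i(C_i)$ is a direct sum over cells, so we may fix two cells $B_1,B_2$. Define $\Pi_{B_i}$ as in Step 3.

Suppose that
$$0\ne\eta\in\langle B_1\rangle\otimes P_{d_1}\otimes\langle B_2\rangle\otimes P_{d_2}\otimes W^*$$
annihilates the sum, and that its coefficients span $r$ dimensions of $W^*$. Such triples $(\eta,C_1,C_2)$ depend on at most $3.9ur+O(1)$ parameters.

Contract $\eta$ with all linear forms on $V_2$, and multiply the results by $P_{D-d_1}\otimes C_1$. The products span a space $Q_1\subset\langle B_1\rangle\otimes P_D\otimes H\otimes W^*$. Define $Q_2$ similarly. For each $\pi\in\Pi_{B_i}$, the restriction of $\iota$ to $B_i\wedge\pi$ must be orthogonal to $Q_i$.

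If a family of polynomials of degree at most $d_i$ has coefficients spanning $r'$ dimensions, its $K$-rank is at least $r'/(d_i+1)$. Its products with $P_{D-d_i}\otimes C_i$ therefore span at least $\gamma_ir'$ dimensions, where
$$\gamma_i=\rho_i\frac{D-d_i+1}{d_i+1},\qquad |\Pi_{B_i}|\,\gamma_i\ge1.99\,ug .$$

If $B_1\ne B_2$, some vector of each $B_i$ carries coefficients spanning at least $r/g$ dimensions. This gives at least $3.98ur$ conditions on $\iota$.

If $B_1=B_2$, choose linear forms $\lambda_0,\dots,\lambda_g$ that span $\langle B_1\rangle^*$ and sum to zero. The tensors $\lambda_\alpha\otimes\lambda_\beta$ with $\alpha\ne\beta$ span the tensor square. Choose $r$ independent coefficients among the corresponding contractions of $\eta$. Some index $\alpha$ is involved in at least $2r/(g+1)$ of them. Apply the estimate above to $\lambda_\alpha(Q_1)$, and then to $\lambda_\alpha(Q_2)$ modulo the coefficient span of the former. This gives at least $3.98\,ugr/(g+1)$ conditions.

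In both cases the conditions outnumber the parameters. ∎

Call $H$ *good* if Propositions 3 and 4 hold and the vectors $l,l',y$ of all the nonzero $e_\nu$ are jointly independent. By Proposition 3(b), we may identify $H$ with a subspace of $\mathbb H$.

## 4. Trilinear maps

**Lemma 5.** *Let $b_\kappa,b'_\kappa$ be jointly independent vectors in a space $B$, and let $\psi\in B[t]/(b_\kappa+tb'_\kappa)$. Suppose $t^m\psi$ has a representative of degree at most $n$, where $n\ge0$. If $n\ge m$, then $\psi$ has a representative of degree at most $n-m$. If $n\le m-2$, then $\psi=0$.*

*Proof.* Eliminate the $b_\kappa$. The quotient is free. Give $b'_\kappa$ degree $-1$ and the other generators degree $0$. Multiplication by $t$ raises degree by one. For $n\ge0$, the image of $B\otimes P_n$ consists exactly of the elements of degree at most $n$. ∎

Let $H$ be good, and let $C_i\subset H$ have dimension at most $\rho_i$. For a trilinear map $G$ on $V_1\times V_2\times V_3$, write $G[a,b,c]=G(x_1t^a,x_2t^b,x_3t^c)$. Its *differences* are
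$$\delta_1G=G[a,b+1,c]-G[a,b,c+1]$$
and the cyclic analogues $\delta_2G,\delta_3G$. We say that a $W$-valued map $G$ is:

- *balanced* if its differences vanish;
- *regular* if each difference is $\iota$ of a split map;
- *full in slot $i$* if fixing the other two arguments always gives an element of $E_i(C_i)$;
- *admissible* if $G(\cdot,t\xi_2,\xi_3)-G(\cdot,\xi_2,t\xi_3)\in E_1(C_1)$ whenever this is defined, and cyclically.

A map $h$ with values in $T\otimes H$ is *split* if all $h[a,b,c]$ are split. Let $\mathcal F_1$ be the space of maps
$$\theta(\xi_1)\wedge\xi_2\wedge\xi_3,\qquad\theta\in\operatorname{Hom}(V_1,M\otimes P_{D-d_2-d_3}).$$
Define $\mathcal F_2,\mathcal F_3$ similarly, and put $\mathcal F=\sum\mathcal F_i$.

For the slots $(X,Y,Z)$, the space $\mathcal F_i$ comes from $\operatorname{End}(V_i)$, and (1) holds with $\mathcal F_i$ in place of $\mathcal S_i$. Indeed, (1) reduces this to $\sum\theta_i(f_i)/f_i=0$ with $\theta_i\in\operatorname{End}(P_{d_i})$, which forces each $\theta_i$ to be scalar. For these slots, let $\mathcal A$ consist of the maps
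$$(\xi,yf,zf')\mapsto \xi\wedge\alpha(y,z)ff',\qquad\alpha\in\operatorname{Hom}(U\otimes U,\Lambda^2U),$$
and put $\mathcal B=\mathcal F+\mathcal A$.

**Lemma 6.**

*(a) If $G$ is admissible, its differences are $\iota(t^a\phi_1(b,c))$, $\iota(t^b\phi_2(a,c))$ and $\iota(t^c\phi_3(a,b))$. Here $\phi_i$ lies in $\sum_{j\ne i}\mathcal S_j\otimes P_{D-d_i}\otimes C_i$, and*
$$t^a\phi_1(b,c)+t^b\phi_2(a,c)+t^c\phi_3(a,b)=0.\tag{6}$$
*In particular, $G$ is regular.*

*(b) If $G$ is regular and full in slot 1, then $G=\iota(\xi_1\wedge(\psi+\alpha))$. Here all $\psi[b,c]$ are split with coefficients in $P_{D-d_1}\otimes C_1$. The map $\alpha$ is the $k[t]$-bilinear extension of a map with coefficients in $P_{D-D'}\otimes C_1$. In particular, $\alpha=0$ if $D'>D$.*

*Proof.* (a) Write $\delta_1G=\iota(t^ax_1\wedge\varphi_1(b,c))$, and cyclically. The differences sum to zero around the triangle
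$$(a+1,b,c),\ (a,b+1,c),\ (a,b,c+1)$$
and around the triangle
$$(a,b+1,c+1),\ (a+1,b,c+1),\ (a+1,b+1,c).$$
These are the equations of system III. Apply Proposition 3(a), discard the $J$-valued parts, and use Proposition 3(b).

(b) Write $G=\iota(\xi_1\wedge\chi)$. Consider bilinear maps with coefficients in $k[t]\otimes C_1$, modulo split maps and $J$-valued maps. Since $H$ is good, this module has the form in Lemma 5. By system I, we have $\chi[b+1,c]\equiv t\chi[b,c]\equiv\chi[b,c+1]$ in it. Thus $t^{d_2+d_3}\chi[0,0]$ has a representative of degree at most $D-d_1$. Since $D-D'$ is a multiple of $d$, Lemma 5 supplies $\alpha$. ∎

**Lemma 7.**

*(a) A regular map that is full in slots 2 and 3 lies in $\iota(\mathcal F_1\otimes(C_2\cap C_3))$. If it is also full in slot 1, it equals $\iota(c\,\xi_1\wedge\xi_2\wedge\xi_3)$ with $c\in P_{D-D'}\otimes(C_1\cap C_2\cap C_3)$.*

*(b) For the slots $(Z,Z,Y)$ or $(Y,Y,Z)$, an admissible map that is full in slot 3 lies in*
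$$\iota\big(\mathcal F_1\otimes(C_2\cap C_3)+\mathcal F_2\otimes(C_1\cap C_3)\big).$$

*In the remaining parts the slots are $(X,Y,Z)$.*

*(c) The map $\iota$ is injective on $\mathcal B\otimes H$. If $h\in\mathcal B\otimes H$ and $\iota h\in\mathbb H$, then $h$ factors through $T$.*

*(d) If $G\in\mathbb H+\iota(\mathcal B\otimes H)$ is full in slot 3, then $G\in\iota((\mathcal F_1+\mathcal F_2)\otimes C_3)$. The same holds with 2 and 3 interchanged.*

*(e) Let $G$ be admissible with all $C_i=kw$. Suppose that $G(\cdot,yf,zf')+G(\cdot,zf,yf')\in E_1(kw)$ for all $y,z,f,f'$. Then $G\in\mathbb H+w\mathcal B$.*

*Proof.* (a) Apply Lemma 6(b) in both slots. System II shows that both maps $\alpha$ are split modulo $J$. By Proposition 3(b), the two expressions give the same split lift of $G$. This lift has coefficients in $k[t]\otimes(C_2\cap C_3)$ and is $k[t]$-linear in $\xi_2,\xi_3$. By (1), its components lie in $\mathcal S_1$. This proves the first statement. The second follows by applying the first twice.

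(c) Write $h$ as a split map plus an element of $\mathcal A\otimes H$. If $\iota h=0$, system II with $N_1=H$ shows that the latter is split, so $h=0$. If $\iota h\in\mathbb H$, apply this argument to the differences of $h$ and to its symmetrization in $x_2,x_3$. They vanish, so $h$ factors through $T$.

(b) and (d). We first show that in both cases $G=\iota h$, where $h=\xi_3\wedge\psi$ with $\psi$ split, and that the differences of $h$ have the form $t^a\phi_1(b,c)$, $t^b\phi_2(a,c)$, $t^c\phi_3(a,b)$, with $\phi_i$ taking values in $\sum_{j\neq i}\mathcal S_j$.

In (b) this follows from Lemma 6, since $D'>D$. In (d), write $G=w'+\iota(h'+\alpha')$ with $w'\in\mathbb H$, $h'\in\mathcal F\otimes H$, and $\alpha'\in\mathcal A\otimes H$ symmetric. Compare this with Lemma 6(b) and symmetrize in $x_2,x_3$, which removes $w'$. System II shows that $\alpha'$ is split and that $\alpha$ is split modulo $J$. So $h$ exists, and by Proposition 3(b) its differences are those of an element of $\mathcal F\otimes H$.

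Since $h$ is $k[t]$-linear in $\xi_3$, summing its differences and using (1) gives
$$h[a,b,0]=t^b\theta_1(a)+t^a\theta_2(b),\qquad\theta_i(\cdot)\in\mathcal S_i\otimes k[t]\otimes C_3.$$
The two summands are independent modulo $\mu$. So, modulo $\mu$, they satisfy the degree bounds that define $\mathcal F_1$ and $\mathcal F_2$.

In (d), consider the $\mu$-components. We may add $t^af$ to $\theta_1(a)$ and subtract $t^bf$ from $\theta_2(b)$, for a polynomial $f$. Choose $f$ so that $\deg\theta_1(d_1)\le d_1$. The bound on $h[d_1,b,0]$ then gives $\deg\theta_2(b)\le d_2$, and the bound on $h[a,d_2,0]$ gives $\deg\theta_1(a)\le d_1$. This proves (d).

In (b) we have $\mu=0$. The coefficients of $\delta_2h$ lie in $k[t]\otimes C_2$, so $\theta_1(a)\equiv t^a\theta_1(0)$ modulo $C_2$. Since $\deg\theta_1(a)\le d<d_1$, we get $\theta_1\equiv0$ modulo $C_2$. The same argument applies to $\theta_2$.

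(e) Using (1), decompose (6) into scalar equations. Every polynomial solution has the form
$$\phi_1=t^cA_2(b)-t^bA_3(c),\quad\phi_2=t^aA_3(c)-t^cA_1(a),\quad\phi_3=t^bA_1(a)-t^aA_2(b).$$
To see this, take $A_2(b)=-\phi_3(0,b)$, $A_3(c)=\phi_2(0,c)$ and $A_1(a)=\phi_3(a,0)+t^aA_2(0)$. We may add $t^nf$ to every $A_i(n)$.

For a component in a complement of $k\mu$ in $\mathcal S_1$, we have $\phi_1=0$, and we arrange that $A_2=A_3=0$. We treat $\mathcal S_2$ and $\mathcal S_3$ likewise. For the $\mu$-component, we arrange that $\deg A_1(d_1-1)\le d_1+1$. In each case the degree bounds on the $\phi_i$ then give $\deg A_i(n)\le d_i+1$ for all $i,n$.

The map
$$\operatorname{End}(P_m)\to P_{m+1}^{\,m},\qquad\theta\mapsto\big(\theta(t^{n+1})-t\theta(t^n)\big)_{0\le n<m}$$
has only the scalars as kernel, so it is onto by counting dimensions. Hence we can subtract an element of $w\mathcal F$ to make $G$ balanced. The hypotheses persist.

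The alternating part of $G$ now lies in $\mathbb H$. Its symmetric part is balanced and full in slot 1. By Lemma 6(b) and Proposition 3(b), it has a balanced lift $\xi_1\wedge\chi$, so it lies in $w\mathcal A$. ∎

## 5. The algebra

### Sample points

Let $\Phi$ be a linear map from $\mathbb H$ to the space of trilinear maps $X\times Y\times Z\to W$. For $e$ special and $w\in\mathbb H_e$, consider the condition
$$\Phi(w)(q,\cdot)\in E_Z(kw)\quad\text{for all }q\in X\otimes Y\text{ with wedge product in }k[t]e.\tag{7}$$
The pairs $(e,w)$ form an irreducible variety. Let $\mathcal U$ be the open subset on which $\dim E_Z(kw)$ is maximal. It is invariant under $GL(L)\times GL(U)$, so it meets the fibre over every $e$.

On $\mathcal U$, (7) is a linear condition on $\Phi$ that varies algebraically. So, for some $m$, condition (7) at $m$ general pairs $(e^{(i)},w^{(i)})$ implies it on all of $\mathcal U$. Choose the $e^{(i)}$ general. Then choose the $w^{(i)}$ and a basis $v_0,\dots,v_n$ of $\mathbb H$ general.

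### The configuration

Write $w^{(i)}=\sum_jc_{ij}v_j$, with nonzero rational $c_{ij}$. Put $s_{ij}=\sum_{1\le r\le j}c_{ir}v_r$, and consider the planes
$$\mathbb P\langle v_0,\ s_{i,j-1},\ v_j\rangle\subset\mathbb P(\mathbb H),\qquad2\le j\le n.$$

*Any three of these planes lie in a good $H$.* To see this, take the at most three $w^{(i)}$ involved. Extend them, using some of the nine spanning vectors, to a basis of the total span. The stabilizer of these $w^{(i)}$ in $GL(\mathbb H)$ acts on the choices of $(v_j)$ without changing their coordinates $c_{ij}$. It acts transitively on the extensions to an independent tuple of the given length. So the resulting tuple is general.

Every rational point of a projective plane can be obtained from a rational projective frame by finitely many joins and intersections. In the plane with indices $(i,j)$, start from the frame
$$[s_{i,j-1}],\quad[v_0+s_{i,j-1}],\quad[v_j],\quad[v_0+v_j],$$
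using $v_1$ in place of $s_{i1}$ when $j=2$. Construct $[s_{ij}]$ and $[v_0+s_{ij}]$. When $j=n$, also construct $[w^{(i)}]$.

Let $\Gamma$ be the finite set of all lines used, including the six lines joining the points of each frame. A *point* of $\Gamma$ is any point lying on at least two of its lines. Every line has at least three points, as one sees by intersecting it with the six lines in its plane. The incidence graph is connected.

Choose a rational vector $w_p$ for each point $p$, using $v_j$ and $v_0+v_j$ for the points they represent. We identify each line with its two-dimensional subspace of $\mathbb H$.

### The cubic map

Let
$$V=\bigoplus_{p\in\ell}X_{p\ell}\ \oplus\ \bigoplus_\ell Y_\ell\ \oplus\ \bigoplus_pZ_p$$
be a sum of copies of $X,Y,Z$, called *blocks*. For a block $b$, write $V_b$ for the summand. Put $C_b=\ell$ if $b=Y_\ell$, and $C_b=kw_p$ if $b=X_{p\ell}$ or $b=Z_p$.

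A *flag* is a triple $(X_{p\ell},Y_\ell,Z_p)$. Two distinct blocks are *adjacent* if they lie in a common flag. An adjacent pair determines its flag, and three pairwise adjacent blocks form a flag.

Define $F:\operatorname{Sym}^3V\to W$ by
$$F(x,y,z)=w_p(x\wedge y\wedge z)$$
on each flag, and by zero on all other triples of blocks. Put $A=\operatorname{Sym}V/I$, where
$$I_2=\{q:F(q,\cdot)=0\},\qquad I_3=\ker F,\qquad I_j=\operatorname{Sym}^jV\quad(j\ge4).$$
This algebra is defined over $\mathbb Q$. We have $A_2=\bigoplus_bE_b$, where $E_b=E_b(C_b)\subset\operatorname{Hom}(V_b,W)$. Proposition 4 gives $A_3=W$.

By Proposition 3(c), the kernel of $R_b\otimes P_{D-d_b}\otimes C_b\to E_b$ is its intersection with $J$. It follows that no nonzero element of $V$ annihilates $V$. So the socle of $A$ is $A_3$.

Every local calculation below involves at most three lines of $\Gamma$, so it takes place in a good $H$.

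## 6. Vanishing in nonnegative degrees

There are no homomorphisms $I\to A$ of degree at least two. A homomorphism of degree one is a linear map $I_2\to W$. Extend it to $\operatorname{Sym}^2V$. By Proposition 4, applied to all pairs of blocks and then symmetrized, it has the form $\xi\eta\mapsto\theta(\xi)\eta+\xi\theta(\eta)$ with $\theta:V\to A_2$. Thus $T^1(A)_{>0}=0$.

Let $\varphi:I\to A$ have degree zero. Extend $\varphi|_{I_3}$ to $G:\operatorname{Sym}^3V\to W$. Then
$$G(q,\cdot)\in A_2\qquad(q\in I_2).\tag{8}$$
Call $G$ *trivial* if it lies in $\mathfrak{gl}(V)F+\mathfrak{gl}(W)F$. Trivial maps satisfy (8). If $G$ is trivial, then $\varphi$ agrees with a derivation on $I_3$, and hence also on $I_2$, because the socle is $A_3$. So it suffices to show that (8) implies triviality.

By (8), the restriction of $G$ to any three blocks is admissible. It is full in a slot whenever the other two blocks are nonadjacent. We also use the following elements of $I_2$, in which the same vectors are placed in different blocks:
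$$x_{p\ell}y_\ell-x_{p\ell'}y_{\ell'},\qquad\qquad\sum_{p\in\ell}\kappa_p\,x_{p\ell}z_p\quad\text{when }\sum\kappa_pw_p=0.\tag{9}$$

### Step 1: triples that are not flags

Let $n$ be a block of type $Y$ or $Z$, and let $b\ne n$ be any block. Consider the flags $\{n,a,c\}$. For all but at most one of them, $b$ is adjacent to neither $a$ nor $c$. Call these flags *ordinary*. For an ordinary flag, Lemma 7(a) gives
$$G(\xi,\eta,\zeta)=F(\theta\xi,\eta,\zeta)\quad\text{on }V_b\times V_a\times V_c,\qquad\theta:V_b\to V_n.$$
We compare these maps $\theta$.

*Suppose $n=Z_p$.* By (9), the difference of the components belonging to two ordinary flags is full in all three slots. By Lemma 7(a), it can be nonzero only if $b$ has type $Z$ and $w_p\in C_b$. That would mean $b=n$. So the maps $\theta$ agree.

*Suppose $n=Y_\ell$.* The space $C_b\cap\ell$ is zero or a point of $\Gamma$. Let $p_0$ be that point, or any point of $\ell$ if the intersection is zero. All other points of $\ell$ give ordinary flags.

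For two such points $p,p'$, write $w_{p_0}=\kappa w_p+\kappa'w_{p'}$, and let $G_0,G_p,G_{p'}$ be the corresponding components. The map $G_0$ is full in one of the slots $X_{p_0\ell}$, $Z_{p_0}$. By (9), $G_0-\kappa G_p-\kappa'G_{p'}$ is full in slot $b$. Lemma 6(b) and system II give split lifts of both maps. By Proposition 3(b), we obtain an identity
$$h_0\otimes w_{p_0}-\kappa h_p\otimes w_p-\kappa'h_{p'}\otimes w_{p'}\equiv0\pmod{C_b},$$
where $G_p=w_ph_p$, and similarly for the others. Apply a linear form on $H$ that kills $C_b+kw_{p_0}$ but not $w_p$. This gives $h_p=h_{p'}$. So the maps $\theta$ agree for $p\ne p_0$.

For every $(b,n)$, subtract the trivial map defined by this common $\theta$. A component belonging to an ordinary flag has only one adjacent pair, so only one subtraction affects it. For each $(b,n)$, all components but at most one now vanish. By (9), the remaining one is full in slot $b$.

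Consequently, a non-flag component is full in each slot, except possibly when the other two blocks are an incident pair $Y_\ell,Z_p$. There are three cases.

- **No incident pair.** All slots are full. By Lemma 7(a), a nonzero component requires exactly one $X$-block, $D'\le D$, and a vector common to the three spaces $C_b$. The other two blocks must then be the same $Z_p$. The component is both symmetric and alternating in them, so it vanishes.
- **One incident pair.** By Lemma 7(a), the component comes from a map $V_b\to X_{p\ell}$.
- **Two incident pairs.** By Lemma 7(b), it is a sum of two such terms. If two blocks coincide, we average the two maps.

A map $V_b\to X_{p\ell}$ affects only the component $(b,Y_\ell,Z_p)$. We may therefore assume that $G$ is supported on flags.

### Step 2: flags

Let $G_{p\ell}$ be the flag components. Lemma 7(e) gives $G_{p\ell}\in\mathbb H+w_p\mathcal B$. By (9) and Lemma 7(d),
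$$G_{p\ell}-G_{p\ell'}\in w_p(\mathcal F_1+\mathcal F_2),\qquad\sum_{p\in\ell}\kappa_pG_{p\ell}\in\iota\big((\mathcal F_1+\mathcal F_3)\otimes\ell\big)\tag{10}$$
whenever $\sum\kappa_pw_p=0$.

For any linear $\Phi$ as in §5, the maps $G'_{p\ell}=G_{p\ell}-\Phi(w_p)$ also satisfy (10). Call $p$ *fixed* if $G'_{p\ell}\in w_p\mathcal B$ for one, and hence every, $\ell\ni p$. Call $\ell$ *fixed* if $G'_{p\ell}\in\iota(\mathcal B\otimes\ell)$ for all $p\in\ell$. By (10), a line through two fixed points is fixed. By (10) and Lemma 7(c), the intersection of two fixed lines is fixed.

Choose $\Phi$ so that every $[v_j]$ is fixed. At the point $[v_0+v_j]$ of the line $\langle v_0,v_j\rangle$, we then have $G'=v_0h+v_jh'$ with $h,h'\in\mathcal B$. Adding $v_j(h'-h)$ to $\Phi(v_j)$ makes this point fixed as well. By the construction of $\Gamma$, all lines and points are now fixed. Thus
$$G_{p\ell}=\Phi(w_p)+w_ph_{p\ell},\qquad h_{p\ell}\in\mathcal B.$$

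Every line has at least three points. So (10) and Lemma 7(c) give
$$h_{p\ell}-h_{p\ell'}\in\mathcal F_1+\mathcal F_2,\qquad h_{p\ell}-h_{p'\ell}\in\mathcal F_1+\mathcal F_3.$$
By connectedness, we may absorb a constant into $\Phi$ and assume that all $h_{p\ell}$ lie in $\mathcal F$. In
$$\mathcal F/\mathcal F_1=\mathcal F_2/k\mu\ \oplus\ \mathcal F_3/k\mu,$$
the first component of $h_{p\ell}$ depends only on $\ell$, and the second only on $p$. So the family $(w_ph_{p\ell})$ comes from endomorphisms of the blocks. Subtracting it leaves $G_{p\ell}=\Phi(w_p)$.

We still have $\Phi(w_p)\in\mathbb H+w_ph_p$ with $h_p\in\mathcal B$. By Lemma 7(c) and connectedness, the differences $h_p-h_{p'}$ factor through $T$. After one more trivial subtraction, there is therefore a single $\alpha\in\mathcal A$ with
$$\Phi(w)-w\alpha\in\mathbb H\qquad\text{for all }w\in\mathbb H.\tag{11}$$

### Step 3: the map $\Phi$

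At the points $[w^{(i)}]$, condition (8) gives (7). Hence (7) holds on all of $\mathcal U$.

Fix a special $e$ and a general $w\in\mathbb H_e$. By (11), $\Phi(w)$ is balanced. For $f\in P_{4d-1}$, write $\Phi(w)(ef,\zeta)=w(r(f)\wedge\zeta)$ with $\deg r(f)\le4d$. Proposition 3(c) gives $r(tf)\equiv tr(f)$ modulo $e$. By Lemma 5, there is $e'\in L\otimes U\otimes P_1$ such that
$$\Phi(w)(e\otimes zf)=w(e'\wedge zf)\qquad(z\in U,\ f\in P_{D-1}).\tag{12}$$

Compare (12) for general $w,w'\in\mathbb H_e$ and for their sum. Proposition 3(c), applied to the tuple $(w,w')$ with $N_1=P_1\otimes H$, shows that $e'$ is independent of $w$ modulo $ke$. So one $e'$ works for all $w\in\mathbb H_e$.

Choose a basis $a_0=\mathrm{id},a_1,\dots$ of $\operatorname{End}(W)$, and write
$$\Phi(w)=\sum_\nu a_\nu\,w\,\Theta_\nu,\qquad\Theta_\nu:L\otimes U\otimes U\otimes P_D\to T.$$
By (11), $\Theta_0-\alpha$ and all $\Theta_\nu$ with $\nu\ne0$ are alternating in the two factors $U$. By (12), each $\Theta=\Theta_\nu$ satisfies
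$$\Theta(e\otimes zf)=e'\wedge zf+e\wedge\beta(zf)$$
for some $\beta\in\operatorname{End}(U\otimes P_{D-1})$, with $e'=0$ when $\nu\ne0$.

The pair $(e',\beta)$ is unique up to multiples of $(e,-\mathrm{id})$ and maps $\beta$ with values in $y\otimes P_{D-1}$. By Lemma 1, we can take $\beta$ independent of $e$, and $e'=\psi(l,y)+\psi'(l',y)$ with $\psi,\psi'$ bilinear. For $\nu\ne0$ we can take $\psi=\psi'=0$. Separating $l$ and $l'$ gives, for $f\in P_{D-1}$,
$$\begin{aligned}\Theta(l,y,z,f)&=\psi(l,y)\wedge zf+l\wedge y\wedge\beta(zf),\\ \Theta(l,y,z,tf)&=\psi'(l,y)\wedge zf+l\wedge y\wedge t\beta(zf).\end{aligned}$$

Comparing the two formulas for $\Theta(l,y,z,t)$ shows that $\psi'-t\psi=c\,l\wedge y$ for some $c=c_0+c_1t+c_2t^2$. Therefore
$$\Theta(l,y,z,f)=f\,\Theta(l,y,z,1)+c\,\frac{df}{dt}\;l\wedge y\wedge z\qquad(f\in P_D).$$

The operators $c\,\frac d{dt}-nc_2t$ preserve $P_n$ and satisfy the Leibniz rule. So the operator with $n=D$ defines an element of $\mathcal F$. After subtracting it, $\Theta$ is $k[t]$-linear in $f$. The degree bound then forces
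$$\Theta(l,y,z,f)=f\cdot\big(\psi_0(l,y)\wedge z+l\wedge y\wedge\theta(z)\big),$$
with $\psi_0\in\operatorname{End}(L\otimes U)$ and $\theta\in\operatorname{End}(U)$.

For $\nu\ne0$ we have $c=0$ and $\psi_0=0$, and alternation makes $\theta$ scalar.

For $\nu=0$, set $z=y$. Since $\Theta_0-\alpha$ is alternating, $\psi_0(l,y)\wedge y\in l\otimes\Lambda^2U$. Thus $\psi_0(l,y)\in l\otimes U+L\otimes y$, and $\psi_0$ is split by (2). Hence $\Theta_0\in\mathcal F$.

So $\Phi(w)=a\,w+wh$ with $a\in\operatorname{End}(W)$ and $h\in\mathcal F$. This means that $G$ is trivial, and $T^1(A)_0=0$.

## 7. Vanishing in negative degrees

We use one observation. Let $v,\eta\in M\otimes K$ and $0\ne w\in H$. Let $\zeta$ range over a subspace of codimension at most three in $L$ or in $U$. Then
$$(v\wedge\zeta)\otimes w\in(\eta\wedge(M\otimes K))\otimes H+J\ \text{ for all }\zeta\quad\Longrightarrow\quad v\in K\eta.\tag{13}$$
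Otherwise these elements would span at least $u-5$ dimensions modulo $\eta$, whereas $\dim_KJ\le12$.

Let $\varphi:I\to A$ have degree $-1$, and let $\Psi$ be its restriction to $\operatorname{Sym}^4V$. Then
$$\Psi(q,\xi,\eta)=F(\varphi(q),\xi,\eta)\qquad(q\in I_2).$$
Since the socle is $A_3$, it suffices to make $\Psi$ vanish by subtracting a derivation. A subscript on $\varphi(q)\in V$ denotes its component in a block.

**Quadruples containing no flag.** A component of $\Psi$ vanishes if its four blocks split into two nonadjacent pairs. If there is no such splitting and no flag, then one block $m$ is adjacent to the other three, say $a,b,c$, and these are pairwise nonadjacent.

Let $\{m,c,n\}$ be a flag. For $\xi\in V_a$, $\eta\in V_b$ and $\zeta\in V_c$, take the $E_m$-component of $\varphi(\xi\eta)\zeta=\varphi(\xi\zeta)\eta$. By (13), $\varphi(\xi\eta)_n\in K\eta$. By symmetry it also lies in $K\xi$. So it vanishes for general $\xi,\eta$, and hence always. This component of $\Psi$ is therefore zero.

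**Squares of blocks.** For $\xi,\eta\in V_b$, put $\chi(\xi,\eta)=\varphi(\xi\eta)_b$. Take a flag $\{b,c,m\}$ and the relation $q=(t\xi)\zeta-\xi(t\zeta)$, with $\zeta\in M_c$. Apply $\varphi$ to $\eta q$ and take the $E_m$-component. By (13),
$$\chi(t\xi,\eta)-t\chi(\xi,\eta)\in K\eta.$$
Thus $\chi(xt^i,yt^j)\equiv t^{i+j}\chi(x,y)$ modulo $Kx+Ky$. Taking $i=j=d_b$ and comparing degrees shows that all these classes vanish.

By Lemma 1 and symmetry, we can write $\chi(xt^i,yt^j)=\lambda_{ij}(y)x+\lambda_{ji}(x)y$ with $\lambda_{ij}:M_b\to P_{d_b}$ linear. The displayed relation gives $\lambda_{i+1,j}=t\lambda_{ij}$, so each $\lambda_{0j}$ takes values in $k$. Hence
$$\chi(\xi,\eta)=\lambda(\eta)\xi+\lambda(\xi)\eta$$
for some $\lambda\in V_b^*$. These forms together define a derivation of degree $-1$. After subtracting it, $\chi=0$ for every block.

**Quadruples containing a flag.** Fix a block $b$. We claim that for every flag $\tau$ there is $\lambda_\tau\in V_b^*$ with
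$$\Psi(\eta,\cdot,\cdot,\cdot)|_\tau=\lambda_\tau(\eta)\,F|_\tau\qquad(\eta\in V_b).$$
If $b\in\tau$, this holds with $\lambda_\tau=0$, because $\chi=0$. Otherwise $b$ is nonadjacent to two blocks $a,c$ of $\tau$. For $\xi\in V_a$ and $\zeta\in V_c$ we have $\varphi(\eta\xi)\zeta=\varphi(\eta\zeta)\xi$. By (13), $\varphi(\eta\xi)_a\in K\xi$ for all $\xi$. By linearity the multiplier is independent of $\xi$, and the degree bound makes it a constant. This proves the claim.

Now take a relation $q=\sum\kappa_\tau\xi_\tau\zeta_\tau$ from (9), involving two flags through $n=Z_p$ or three flags through $n=Y_\ell$. The $E_n$-component of $\varphi(q)\eta$ is represented, up to sign, by
$$(\xi\wedge\zeta)\otimes\sum\kappa_\tau\lambda_\tau(\eta)w_\tau ,$$
where $w_\tau$ is the vector of the point of $\tau$.

This component is zero if $b$ is not adjacent to $n$. Otherwise let $\{b,n,c\}$ be the flag containing them, with vector $w$. The component is then also represented by $\pm(\varphi(q)_c\wedge\eta)\otimes w$. Taking $\eta$ in the common kernel of the $\lambda_\tau$ and using (13) gives $\varphi(q)_c=0$.

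In both cases $\sum\kappa_\tau\lambda_\tau\otimes w_\tau=0$, so the $\lambda_\tau$ involved are equal. By connectedness, all $\lambda_\tau$ are equal. They vanish when $b\in\tau$, so they all vanish. Thus $\Psi=0$, and $T^1(A)_{-1}=0$.

**Lower degrees.** Let $\varphi$ have degree $-2$. For $\xi\in V$, the map $\xi\varphi$ has degree $-1$, so $\varphi(q)\xi$ is a directional derivative of $q$ for every $q\in I_2$. The space $I_2$ is spanned by quadrics that omit some block. Choosing $\xi$ in an omitted block gives $\varphi(I_2)=0$. In degrees below $-2$ this vanishing is automatic.

Among any four blocks, two have the same type. So $I_2$ generates $I$ in degrees at least four, and $\varphi$ vanishes there. Then $\varphi(I_3)$ lies in the socle and has degree less than three, so it is zero. Hence $\varphi=0$.

All graded pieces of $T^1(A)$ vanish over $\overline{\mathbb Q}$, and therefore over $\mathbb Q$. This proves the Theorem. ∎
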